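\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{{\rm i}}
\newcommand{\ep}{\epsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Infinite time blow-up and oscillation of radial solutions of the planar cubic Schr\"odinger equation near the ground state}
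\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider radial solutions of the focusing cubic nonlinear Schr\"odinger equation in $\R^2$ with data close to the ground state in $H^1$. We construct global solutions which decompose into one soliton and a small free wave, and for which the frequency of the soliton follows, after a change of time, any prescribed positive continuous function. In particular, there are radial solutions with mass arbitrarily close to that of the ground state which blow up in infinite time, and others which oscillate forever between concentration and spreading. The frequency obeys Newton's equation, with a force equal to the excess of mass of the soliton. We control this force by small wave packets, which add mass to the soliton or remove it through a three wave resonance.

\medskip
\noindent\textbf{\textit{Keywords---}} Nonlinear Schr\"odinger equation; ground states; infinite time blow-up; oscillation
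\end{abstract}

\tableofcontents

\section{Introduction}

We study the mass critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\im\partial_tu=-\Delta u-|u|^2u,\qquad (t,x)\in\R\times\R^2,
\end{equation}
with radial data in $H^1(\R^2,\C)$. The mass and the energy
\[
Q(u)=\frac12\int|u|^2dx,\qquad E(u)=\frac12\int|\nabla u|^2dx-\frac14\int|u|^4dx
\]
are conserved. Let $\phi$ be the positive radial $H^1$ solution of $-\Delta\phi+\phi=\phi^3$, and set $\phi_\omega(x)=\sqrt\omega\,\phi(\sqrt\omega\,x)$ for $\omega>0$. The ground states $e^{\im\omega t}\phi_\omega$ solve \eqref{nls}, and
\begin{equation}\label{flat}
Q(\phi_\omega)=q:=Q(\phi),\qquad E(\phi_\omega)=0,\qquad\|\nabla\phi_\omega\|_{L^2}=\sqrt\omega\,\|\nabla\phi\|_{L^2}.
\end{equation}

Solutions with $Q(u)<q$ are global \cite{W83} and scatter \cite{KTV,D15}. For $Q(u)=q$ the only solutions which do not scatter are, up to symmetries, the ground state and its pseudo-conformal image \cite{Merle,D23}. For $Q(u)$ slightly larger than $q$ there is a detailed theory of blow-up in finite time. Negative energy solutions blow up at the log--log rate, see Merle--Rapha\"el \cite{MR05,MR06} and, in one dimension, Perelman \cite{Per}. Any other finite time blow-up is either of the same type or at least as fast as the pseudo-conformal one \cite{R05}. Bourgain--Wang \cite{BW} constructed solutions with the pseudo-conformal rate and, equivalently, global solutions which converge to a fixed ground state plus radiation. See also \cite{KS,MRS}.

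Much less is known about global solutions. A basic question is whether they can be unbounded in $H^1$, that is, whether there is blow-up in infinite time. Martel--Rapha\"el \cite{MaR} gave examples with $\|\nabla u(t)\|_{L^2}\sim\log t$. These consist of $K\ge2$ strongly interacting bubbles at the vertices of a regular polygon, so they are not radial and have mass $Kq$. To our knowledge the question has remained open for radial solutions, and for solutions of mass less than $2q$. It has also been unclear whether the frequency of a single soliton must converge when the solution is bounded in $H^1$.

In this paper we answer both questions. Our result is roughly the following.

\begin{theorem}[informal]\label{thm:informal}
Arbitrarily close to $\phi$ in $H^1$ there are radial data whose solutions are global for $t\ge0$ and satisfy
\[
u(t)=e^{\im\theta(t)}\phi_{\omega(t)}+e^{\im t\Delta}u_++o_{H^1}(1),\qquad t\to+\infty,
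\]
where $\omega(t)$ is any prescribed positive continuous function with $\omega(0)=1$, run at a sufficiently slow pace. In particular, each of the following occurs: $\|\nabla u(t)\|_{L^2}\to\infty$; $\omega(t)\to0$; $\omega(t)$ oscillates forever in a compact interval; $\omega(t)$ oscillates between $0$ and $\infty$.
\end{theorem}

\begin{remark}
By the results quoted above, infinite time blow-up is impossible for $Q(u)\le q$. So Theorem \ref{thm:informal} shows that $q$ is the exact mass threshold for it. The theorem prescribes the path of $\omega$, but gives no lower bound on the speed along the path. We also do not claim that $xu(0)\in L^2$, and so we draw no conclusion on finite time blow-up rates in $H^1$.
\end{remark}

\noindent The precise statement is Theorem \ref{thm:main}.

Single bubbles with unusual behavior at infinite time are known for other critical equations. We mention Martel--Merle--Rapha\"el \cite{MMR} for the critical gKdV equation, Donninger--Krieger \cite{DK} for the energy critical wave equation, and Gustafson--Nakanishi--Tsai \cite{GNT} for the harmonic map heat flow. The closest work in method is that of Chen--Holmer--Shen \cite{CHS} on the quintic wave equation in $\R^3$. They change the shape of a soliton by quadratic impulses from radiation packets of summable amplitudes, acting over longer and longer intervals. We use packets in the same way, but the mechanism which moves the soliton is different.

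We now describe the proof. It starts from an idea of Cuccagna--Maeda \cite{CM}, who built on Comech--Pelinovsky \cite{CP}. At a frequency where $\partial_\omega Q(\phi_\omega)=0$ the linearized operator has a four dimensional generalized kernel. One of the four corresponding coordinates can be replaced by the mass $Q$, and another is the phase. The remaining two, the frequency $\omega$ and a momentum $\lambda$, approximately satisfy Newton's equation
\begin{equation}\label{newton}
A(\omega)\dot\omega=\lambda,\qquad\dot\lambda=-V_Q'(\omega),\qquad V_Q(\omega)=E(\phi_\omega)+\omega\big(Q(\phi_\omega)-Q\big),
\end{equation}
with $A>0$. In \cite{CM} the mass of the ground states has a nondegenerate minimum, $V_Q$ is a well when $Q$ is slightly above this minimum, and $\omega$ is shown to oscillate in the well for long times.

For \eqref{nls} every frequency is degenerate, and \eqref{flat} gives $V_Q(\omega)=-(Q-q)\omega$. There is no well. However, the slope of $V_Q$ is the excess of mass, and the relevant mass is that of the soliton alone, without the distant radiation. This mass can be changed.

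Let a packet of amplitude $\ep$ hit an exact ground state. It changes $\lambda$ by about $\ep^2$, and at order $\ep^2$ it leaves the mass of the soliton unchanged. But if it contains three frequencies with $\nu_1+\nu_2=\nu_3$, it changes this mass by $\Gamma\ep^3$. As with the Fermi golden rule (see e.g.\ \cite{SW}), $\Gamma$ is an integral of generalized eigenfunctions. Unlike the golden rule, it depends on the phase of the packet and takes both signs. We prove that $\Gamma\ne0$ by a computation at high frequency, so no spectral or numerical hypothesis is needed. By \eqref{newton}, after a time of order $\ep^{-3/2}$ the frequency has moved by an amount of order one, in the direction given by the sign of $\Gamma$. The contribution of the initial impulse is negligible on this time scale. On the same time scale it is enough that the force contains no term linear in the remainder, so the higher order normal forms of \cite{CM} are not needed.

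We carry out the construction for $t\to-\infty$ and reverse time at the end. Suppose that $u'$ converges as $t\to-\infty$ to a ground state of frequency $\omega'$ plus radiation. We send a very small packet, at a very early time, on a ground state of a nearby frequency $\omega_-$, and we arrange that the resulting drift ends at $\omega'$ with the correct phase. The new solution is as close to $u'$ as we wish on any given bounded time interval, but its limiting frequency is $\omega_-$. Infinitely many such steps give the theorem.

The paper is organized as follows. In Section \ref{sec:setup} we introduce the framework and state the main results, Theorems \ref{thm:main} and \ref{thm:step}. In Section \ref{sec:newton} we derive \eqref{newton} in the presence of radiation. In Section \ref{sec:packet} we construct the packet. In Section \ref{sec:proofs} we prove the main results. The appendix contains the proofs of Lemmas \ref{lem:linear} and \ref{lem:Y} and of Proposition \ref{prop:BW}.

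\section{Set up and main result}\label{sec:setup}

\subsection{Notation}
\begin{itemize}
\item All functions of $x$ are radial, and $H^1$ means $H^1_{\rm rad}(\R^2,\C)$. We set $\<f,g\>=\Re\int f\bar g\,dx$, $\hat f(\xi)=\int e^{-\im x\cdot\xi}f\,dx$ and $\|f\|_{\loc}=\|e^{-|x|/4}f\|_{L^2}$.
\item We write $f\lesssim g$ for $f\le Cg$, and $f=O(|t|^{-\infty})$ if $|f|\le C_K|t|^{-K}$ for every $K$.
\item We set $n(u)=|u|^2u$, $S_\omega=E+\omega Q$ and $\cT_\omega=\{e^{\im\theta}\phi_\omega:\theta\in\R\}$. Distances are taken in $H^1$.
\item For a function $B(t,x)$ we set $e[B]=\im\partial_tB+\Delta B+n(B)$.
\item For $f$ defined on a time interval $I$ and $t\in I$, we set $I_t=I\cap[t-1,t]$ and
\[
[f](t)=\|f\|_{L^\infty(I_t,H^1)}+\|f\|_{L^4(I_t,L^\infty)}.
\]
The Leibniz rule and H\"older's inequality give
\begin{equation}\label{tri}
\|f_1f_2f_3\|_{L^1(I_t,H^1)}\lesssim[f_1](t)\,[f_2](t)\,[f_3](t).
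\end{equation}
\end{itemize}
We use the standard Cauchy theory \cite{Caz}: \eqref{nls} is locally well posed in $H^1$, solutions belong to $L^4_tW^{1,4}_x\subset L^4_tL^\infty_x$ on compact time intervals, and they continue as long as they are bounded in $H^1$.

\subsection{The linearized operator}
For $\rho=a+\im b$ with $a,b$ real we set
\[
\cL_\omega\rho=L_{+,\omega}a+\im L_{-,\omega}b,\qquad L_{+,\omega}=-\Delta+\omega-3\phi_\omega^2,\qquad L_{-,\omega}=-\Delta+\omega-\phi_\omega^2.
\]
Then $\cL_\omega$ is symmetric for $\<\cdot,\cdot\>$, and
\[
S_\omega'(\phi_\omega+\rho)=\cL_\omega\rho-\cN_\omega(\rho),\qquad\cN_\omega(\rho)=\phi_\omega(2|\rho|^2+\rho^2)+|\rho|^2\rho.
\]
We drop the index when $\omega=1$. Let $\psi_\omega=\partial_\omega\phi_\omega$ and $\chi_\omega=-|x|^2\phi_\omega/(8\omega)$. A direct computation gives
\begin{equation}\label{chain}
\begin{gathered}
L_{-,\omega}\phi_\omega=0,\qquad L_{+,\omega}\psi_\omega=-\phi_\omega,\qquad L_{-,\omega}\chi_\omega=\psi_\omega,\\
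\<\phi_\omega,\psi_\omega\>=0,\qquad A(\omega):=\<\psi_\omega,\chi_\omega\>=\frac{\|x\phi_\omega\|_{L^2}^2}{16\omega^2}>0.
\end{gathered}
\end{equation}
We recall the following facts from \cite{W85,Kw}. The function $\phi$ and its derivatives are $O(e^{-|x|})$. The operator $L_-$ is nonnegative with kernel $\R\phi$. The operator $L_+$ is invertible on radial functions, and $\<L_+a,a\>\ge0$ if $a\perp\phi$.

It follows that on $\phi^\perp$ the form of $L_+$ vanishes only on $\R\psi$. Since the potentials are compact perturbations, there is $C$ such that, for $|\omega-1|\le1/2$,
\begin{equation}\label{coer}
C^{-1}\|\rho\|_{H^1}^2\le\<\cL_\omega\rho,\rho\>+C\<a,\phi_\omega\>^2\qquad\text{if }\<a,\chi_\omega\>=\<b,\phi_\omega\>=0.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $\im\partial_t\rho=\cL\rho+G$ on $I=[t_0,t_1]$. Then for $t\in I$
\[
[\rho](t)\lesssim(1+t-t_0)^3\|\rho(t_0)\|_{H^1}+\int_{t_0}^t\Big(\|G(s)\|_{H^1}+(1+t-s)^3\|G(s)\|_{\loc}\Big)ds.
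\]
\end{lemma}

\subsection{Incoming waves and incoming solutions}

\begin{definition}\label{def:wave}
An \emph{incoming wave with radiation} $w\in H^1$ is a smooth function $W$ on some $(-\infty,-\tau]\times\R^2$ such that, for some $0<c<C$,
\begin{gather*}
\operatorname{supp}W(t)\subset\{c|t|\le|x|\le C|t|\},\qquad\|W(t)\|_{W^{1,\infty}}+\|\partial_tW(t)\|_{L^\infty}\lesssim|t|^{-1},\\
\|e[W](t)\|_{H^1}=O(|t|^{-\infty}),\qquad\lim_{t\to-\infty}\|W(t)-e^{\im t\Delta}w\|_{H^1}=0.
\end{gather*}
A \emph{profile} is a function $P(t)=e^{\im(\omega t+\theta)}\phi_\omega+W(t)$, with $W$ an incoming wave and $\omega,\theta$ constants. A solution $u$ of \eqref{nls} is \emph{incoming, with frequency $\omega$ and radiation $w$}, if $\|u(t)-P(t)\|_{H^1}=O(|t|^{-\infty})$ as $t\to-\infty$ for such a profile.
\end{definition}

The zero function is an incoming wave. The class of incoming waves is invariant under phase rotations, time translations and the scaling of \eqref{nls}. The sum of two incoming waves is an incoming wave if their supports are disjoint for $t$ near $-\infty$.

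\begin{lemma}\label{lem:Y}
Let $k_0>0$ and $\hat w_*\in C_c^\infty(\{|\xi|>k_0\})$. For small $\ep>0$ there is an incoming wave $Y_\ep$ with radiation $\ep w_*$, defined for $t\le-1$ and supported in $\{k_0|t|\le|x|\le C|t|\}$, such that, uniformly in $\ep$,
\begin{gather*}
\|Y_\ep\|_{H^1}+|t|\big(\|Y_\ep\|_{W^{1,\infty}}+\|\partial_tY_\ep\|_{L^\infty}\big)\lesssim\ep,\qquad\|e[Y_\ep]\|_{H^1}=O(|t|^{-\infty}),\\
\|Y_\ep-\ep e^{\im t\Delta}w_*\|_{H^1}\lesssim\ep^3|t|^{-1}+O(|t|^{-\infty}).
\end{gather*}
\end{lemma}

The next proposition is essentially the construction of Bourgain--Wang \cite{BW}, written in the pseudo-conformal variables. We include a proof because we need the stability statement.

\begin{proposition}\label{prop:BW}
For every profile $P$ there is $\tau>0$ with the following properties.
\begin{enumerate}
\item There is a unique solution $u_P$ on $(-\infty,-\tau]$ with $\|u_P-P\|_{H^1}=O(|t|^{-\infty})$.
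\item If $R\ge\tau$ and $u$ is a solution with $\|u(-R)-P(-R)\|_{H^1}\le R^{-9}$, then $u$ exists on $[-R,-\tau]$ and
\[
\sup_{[-R,-\tau]}\|u-u_P\|_{H^1}\lesssim R^3\|u(-R)-u_P(-R)\|_{H^1}.
\]
\item Suppose that $P(t)\in H^1$ depends continuously on a parameter, that $\omega$ is fixed, and that the constants in Definition \ref{def:wave} and the $H^1$ bound of $W$ are uniform. Then $\tau$ is uniform and $u_P(t)$ depends continuously on the parameter.
\end{enumerate}
\end{proposition}

\subsection{Main theorems}

\begin{theorem}\label{thm:main}
Let $\Omega:[0,\infty)\to(0,\infty)$ be continuous and let $\delta>0$. There exist a radial solution $u\in C([0,\infty),H^1)$ of \eqref{nls}, a function $u_+\in H^1$ and an increasing homeomorphism $\sigma$ of $[0,\infty)$ such that
\[
r(t):=\inf_{\theta\in\R}\big\|u(t)-e^{\im\theta}\phi_{\Omega(\sigma(t))}-e^{\im t\Delta}u_+\big\|_{H^1}
\]
satisfies
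\[
\|u_+\|_{H^1}+\sup_{t\ge0}r(t)\le\delta,\qquad\lim_{t\to+\infty}r(t)=0.
\]
\end{theorem}

\begin{corollary}\label{cor}
For every $\delta>0$, each of the following occurs for some radial solution $u\in C([0,\infty),H^1)$ of \eqref{nls} with $\|u(0)-\phi\|_{H^1}\le\delta$.
\begin{enumerate}
\item $\lim_{t\to\infty}\|\nabla u(t)\|_{L^2}=\infty$.
\item $\liminf_{t\to\infty}\|\nabla u(t)\|_{L^2}\le\delta$ and $\limsup_{t\to\infty}\|\nabla u(t)\|_{L^2}=\infty$.
\item $u$ is bounded in $H^1$, and for every $\omega\in[1,2]$ there are $t_j\to\infty$ and $\theta_j\in\R$ with $e^{\im\theta_j}u(t_j)\rightharpoonup\phi_\omega$ in $H^1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\Omega(0)=1$, and let $\Omega$ respectively tend to $\infty$, oscillate between $0$ and $\infty$, and oscillate between $1$ and $2$. Multiply $u$ by a constant phase, and use \eqref{flat} and $e^{\im t\Delta}u_+\rightharpoonup0$.
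\end{proof}

Theorem \ref{thm:main} follows by iterating the next result. It says that the limiting frequency of an incoming solution can be moved by a fixed proportion with an arbitrarily small change of the solution at finite times. We set
\[
\cT(\omega_-,\omega')=\bigcup\big\{\cT_\omega:\ |\omega-\omega_-|\le3|\omega'-\omega_-|\big\}.
\]

\begin{theorem}\label{thm:step}
There is an absolute constant $\eta_1>0$ with the following property. Let $u'$ be an incoming solution on $(-\infty,0]$ with frequency $\omega'$ and radiation $w'$. Let $\omega_->0$ satisfy $|\omega'/\omega_--1|\le\eta_1$. Let $\delta>0$, and let $t_0\le0$ be such that
\begin{equation}\label{step0}
\dist\big(u'(t)-e^{\im t\Delta}w',\cT_{\omega'}\big)\le\delta\qquad\text{for }t\le t_0.
\end{equation}
Then there is an incoming solution $u$ on $(-\infty,0]$, with frequency $\omega_-$ and radiation $w$, such that
\begin{gather}
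\|w-w'\|_{H^1}+\sup_{t_0\le t\le0}\|u(t)-u'(t)\|_{H^1}\le\delta,\label{step1}\\
\dist\big(u(t)-e^{\im t\Delta}w',\cT(\omega_-,\omega')\big)\le2\delta\qquad\text{for }t\le t_0.\label{step2}
\end{gather}
\end{theorem}

Condition \eqref{step0} holds for every sufficiently negative $t_0$, by Definition \ref{def:wave}.

\section{Newton's equation in the presence of radiation}\label{sec:newton}

If $\|v-e^{\im\theta_0}\phi_{\omega_0}\|_{H^1}=\delta$ and $|\omega_0-1|$ are small, we can write
\begin{equation}\label{mod}
v=e^{\im\theta}(\phi_\omega+\rho),\qquad\rho=a+\im b,\qquad\<a,\chi_\omega\>=\<b,\phi_\omega\>=0,
\end{equation}
with $|\theta-\theta_0|+|\omega-\omega_0|+\|\rho\|_{H^1}\lesssim\delta$. This follows from the implicit function theorem, since the Jacobian in $(\omega,\theta)$ at $\rho=0$ is diagonal with entries $-A(\omega)$ and $-\|\phi\|_{L^2}^2$. The parameters $\omega$ and $\theta$ (modulo $2\pi$) are locally unique. They are $C^1$ in time if $v\in C(I,H^1)\cap C^1(I,H^{-1})$.

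We apply \eqref{mod} to $v=u-B$, where $u$ solves \eqref{nls} and $B$ describes the radiation. We set
\begin{gather*}
N=\|\rho\|_{H^1},\qquad\lambda=\<b,\psi_\omega\>,\qquad M=Q(v)-q,\\
\cS=E(u)-E(B)-\<E'(B),v\>+\omega M.
\end{gather*}

\begin{proposition}\label{prop:newton}
There is $\eta_0>0$ with the following property. Let $u$ be a solution on $I$ and let $B\in C^1(I,H^3)$. Let $h,m,\ell:I\to[0,\eta_0]$ satisfy
\begin{gather*}
\|B\|_{L^\infty}+\|\partial_tB\|_{L^\infty}\le h,\qquad\|e[B]\|_{H^1}\le m,\\
\big\|e^{-|x|/4}(|B|+|\partial_tB|)\big\|_{L^\infty}+\|e[B]\|_{\loc}\le\ell.
\end{gather*}
Suppose that $v=u-B$ has the form \eqref{mod} with $|\omega-1|\le\eta_0$ and $N\le\eta_0$. Then, with absolute constants,
\begin{gather}
|\dot\omega|+|\dot\theta-\omega|\lesssim N+\ell,\label{n1}\\
|A(\omega)\dot\omega-\lambda|+|\dot\lambda-M|\lesssim N^2+\ell,\label{n2}\\
|\dot M|+|\dot\cS-\dot\omega M|\lesssim\ell+mN+h^2N^2+hN^3,\label{n3}\\
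N^2\lesssim|\cS|+M^2+\ell,\qquad|\cS|\lesssim N^2+\ell.\label{n4}
\end{gather}
\end{proposition}

\begin{proof}
Let $D=n(B+v)-n(B)-n(v)$ and $F=e[B]+D$. Then $\im\partial_tv=-\Delta v-n(v)-F$ and $|D|\lesssim|B|^2|v|+|B||v|^2$. Since $|v|\le\phi_\omega+|\rho|$, the Sobolev embedding gives
\begin{equation}\label{Dbound}
\begin{gathered}
\int(|B|+|\partial_tB|)\big(|B||v|^2+|v|^3\big)dx\lesssim\ell+h^2N^2+hN^3,\\
\|D\|_{L^2}\lesssim\ell+N,\qquad\int e^{-|x|/2}|F|\,dx\lesssim\ell.
\end{gathered}
\end{equation}
Substituting \eqref{mod} and setting $G=\cN_\omega(\rho)+e^{-\im\theta}F$, we obtain
\begin{align}
\dot\omega\psi_\omega+\partial_ta&=(\dot\theta-\omega)b+L_{-,\omega}b-\Im G,\label{eqa}\\
-\partial_tb&=(\dot\theta-\omega)(\phi_\omega+a)+L_{+,\omega}a-\Re G.\label{eqb}
\end{align}
The pairing of $G$ with $\phi_\omega$, $\psi_\omega$ or $\chi_\omega$ is $O(N^2+\ell)$. Pair \eqref{eqa} with $\chi_\omega$ and \eqref{eqb} with $\phi_\omega$, and use \eqref{chain} and the time derivatives of the orthogonality conditions. The result is
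\begin{align*}
(A(\omega)+O(N))\dot\omega&=\lambda+O(N)(\dot\theta-\omega)+O(N^2+\ell),\\
(2q+O(N))(\dot\theta-\omega)&=O(N)\dot\omega+O(N+\ell).
\end{align*}
This gives \eqref{n1} and the first half of \eqref{n2}. Next pair \eqref{eqb} with $\psi_\omega$. Since $\<\phi_\omega,\psi_\omega\>=0$ and $L_{+,\omega}\psi_\omega=-\phi_\omega$, we get $\dot\lambda=\<a,\phi_\omega\>+O(N^2+\ell)$. The second half of \eqref{n2} follows, because
\begin{equation}\label{Ma}
M=\<a,\phi_\omega\>+\tfrac12\|\rho\|_{L^2}^2.
\end{equation}

We have $\dot M=\<v,\im F\>$, which is bounded as in \eqref{n3} by \eqref{Dbound}. To differentiate $\cS$, use the conservation of $E(u)$ and the equations $\im\partial_tu=E'(u)$ and $\im\partial_tB=E'(B)+e[B]$. They give
\begin{multline*}
\frac d{dt}\big(E(u)-E(B)-\<E'(B),v\>\big)\\
=\<\partial_tB,E'(u)-E'(B)-E''(B)v\>+\<\im e[B],E'(u)-E'(B)\>.
\end{multline*}
Since $E'(u)-E'(B)=E'(v)-D$, we arrive at
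\[
\dot\cS-\dot\omega M=-\<\partial_tB,2B|v|^2+\bar Bv^2+|v|^2v\>+\<\im e[B],S_\omega'(v)-D\>+\omega\<v,\im D\>.
\]
Now \eqref{n3} follows from \eqref{Dbound} and $\|S'_\omega(v)\|_{H^{-1}}\lesssim N$.

Finally, by \eqref{flat} and \eqref{Dbound},
\begin{align*}
\cS&=S_\omega(v)-S_\omega(\phi_\omega)+O(\ell+h^2N^2+hN^3)\\
&=\tfrac12\<\cL_\omega\rho,\rho\>+O(\ell+h^2N^2+N^3).
\end{align*}
For small $\eta_0$, this together with \eqref{coer} and \eqref{Ma} gives \eqref{n4}.
\end{proof}

\section{A packet which exchanges mass with the ground state}\label{sec:packet}

In this section we construct a scattering solution of $\im\partial_tz=\cL z$. The number $\Gamma$ below will turn out to be the coefficient of $\ep^3$ in the mass gained by the soliton.

\begin{proposition}\label{prop:packet}
Let $k_0>0$ and $\varsigma\in\{1,-1\}$. There exist $w_*$ with $\hat w_*\in C_c^\infty(\{|\xi|>k_0\})$ and smooth functions $Z_1,Z_2$ on $\R\times\R^2$ such that
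\[
z^\kappa=e^{\im\kappa}Z_1+e^{-\im\kappa}\overline{Z_2}
\]
solves $\im\partial_tz=\cL z$ for every $\kappa\in\R$, and the following hold for all $j$ and $\beta$.
\begin{enumerate}
\item $\|Z_1(t)\|_{H^j}+(1+|t|)\|Z_1(t)\|_{W^{j,\infty}}\lesssim1$ for $t\in\R$.
\item $\|Z_2(t)\|_{H^j}+\|e^{-|x|/4}\partial_x^\beta Z_1(t)\|_{L^\infty}=O\big((1+|t|)^{-\infty}\big)$ for $t\in\R$.
\item $\|e^{\im t}Z_1(t)-e^{\im t\Delta}w_*\|_{H^1}=O(|t|^{-\infty})$ as $t\to-\infty$.
\item The continuous function
\[
\Gamma(\kappa)=\int_\R\big\<\partial_\kappa z^\kappa,\ \phi\big(2|z^\kappa|^2+(z^\kappa)^2\big)\big\>\,dt
\]
satisfies $\varsigma\,\Gamma(0)>0$.
\end{enumerate}
\end{proposition}

\subsection{Generalized eigenfunctions}
Let $R_0(k)=(-\Delta-k^2-\im0)^{-1}$, the operator with kernel $\frac\im4H_0^{(1)}(k|x-y|)$. We use the limiting absorption principle \cite{Ag}: with $\<x\>=(1+|x|^2)^{1/2}$,
\begin{equation}\label{lap}
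\|\<x\>^{-1}R_0(k)\<x\>^{-1}\|_{L^2\to H^j}\lesssim k^{j-1},\qquad j=0,1,\quad k\ge1.
\end{equation}
For $\nu=k^2+1$ consider the system
\begin{equation}\label{LS}
\begin{aligned}
f_\nu&=J_0(k|x|)+R_0(k)\big(\phi^2(2f_\nu+g_\nu)\big),\\
g_\nu&=(-\Delta+1+\nu)^{-1}\big(\phi^2(2g_\nu+f_\nu)\big),
\end{aligned}
\end{equation}
where $J_0$ is the Bessel function. By \eqref{lap}, for large $k$ it is solved by a Neumann series for $(\phi f_\nu,\phi g_\nu)\in L^2\times L^2$.

The $k$-derivatives of the kernel of $R_0(k)$ grow at most polynomially, while $\phi$ decays exponentially. Hence the solution is smooth in $\nu$. By elliptic regularity, all derivatives of $f_\nu(x)$ in $(\nu,x)$ grow at most polynomially in $x$, locally uniformly in $\nu$, and $g_\nu$ is a smooth function of $\nu$ with values in the Schwartz class.

Since $|J_0(r)|\lesssim r^{-1/2}$, we have
\begin{equation}\label{J0}
\|\phi J_0(k|\cdot|)\|_{L^2}+\|\<x\>^{-1}J_0(k|\cdot|)\|_{L^3}\lesssim k^{-1/2}.
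\end{equation}
So \eqref{lap} and \eqref{LS} show that $\<x\>^{-1}(f_\nu-J_0(k|\cdot|))$ and $g_\nu$ are $O(k^{-3/2})$ in $L^2$ and $O(k^{-1/2})$ in $H^1$. The inequality $\|f\|_{L^3}\lesssim\|f\|_{L^2}^{2/3}\|f\|_{H^1}^{1/3}$ then gives
\begin{equation}\label{L3}
\|\<x\>^{-1}(f_\nu-J_0(k|\cdot|))\|_{L^3}+\|g_\nu\|_{L^3}\lesssim k^{-7/6}.
\end{equation}

\subsection{The resonance coefficient}
For large $\nu_1,\nu_2$ let $\nu_3=\nu_1+\nu_2$, write $f_j=f_{\nu_j}$ and $g_j=g_{\nu_j}$, and set
\[
\mathcal K(\nu_1,\nu_2)=\int\phi\Big[\bar f_3(f_1f_2+f_1g_2+g_1f_2)+\bar g_3(g_1g_2+g_1f_2+f_1g_2)\Big]dx.
\]
This function is continuous and symmetric.

\begin{lemma}\label{lem:K}
We have $\mathcal K(9k^2+1,16k^2+1)=\dfrac{\phi(0)+o(1)}{6k^2}$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The three wave numbers are $k_1=3k$, $k_2=4k$ and $k_3=(25k^2+1)^{1/2}$. By \eqref{J0}, \eqref{L3} and H\"older's inequality,
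\[
\mathcal K=\int\phi(x)J_0(k_1|x|)J_0(k_2|x|)J_0(k_3|x|)\,dx+O(k^{-13/6}).
\]
Since $J_0(k|x|)$ is the average of $e^{-\im kx\cdot e}$ over unit vectors $e$, the integral equals $\int\hat\phi\,d\mu$. Here $\mu$ is the distribution of $k_1e_1+k_2e_2+k_3e_3$, with $e_1,e_2,e_3$ independent and uniformly distributed on the unit circle.

By the law of cosines, $k_1e_1+k_2e_2$ has density
\[
\pi^{-2}\big[(49k^2-|y|^2)(|y|^2-k^2)\big]^{-1/2}\qquad\text{on }k<|y|<7k.
\]
If $|\xi|\le k^{1/2}$, then $|\xi-k_3e_3|=5k(1+o(1))$ uniformly in $e_3$. So on this disc $\mu$ has density $(1+o(1))/(24\pi^2k^2)$, uniformly. Outside the disc $\hat\phi=O(k^{-\infty})$, and $\mu$ is a probability measure. As $\int\hat\phi\,d\xi=4\pi^2\phi(0)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:packet}]
Let $c\in C_c^\infty(\R,\C)$ be supported where $\nu$ is large and $\nu>k_0^2+1$. Set
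\[
(Z_1,Z_2)(t)=\int c(\nu)e^{-\im\nu t}(f_\nu,g_\nu)\,d\nu,\qquad w_*=\int c(\nu)J_0(\sqrt{\nu-1}\,|x|)\,d\nu.
\]
Then $\hat w_*(\xi)$ is a constant multiple of $c(1+|\xi|^2)$. By \eqref{LS},
\begin{align*}
\im\partial_tZ_1&=(-\Delta+1-2\phi^2)Z_1-\phi^2Z_2,\\
-\im\partial_tZ_2&=(-\Delta+1-2\phi^2)Z_2-\phi^2Z_1.
\end{align*}
Since $\cL z=(-\Delta+1-2\phi^2)z-\phi^2\bar z$, each $z^\kappa$ solves $\im\partial_tz=\cL z$.

Integration by parts in $\nu$ gives 2. It also shows that $\Sigma=\phi^2(2Z_1+Z_2)$ is a Schwartz function of $(t,x)$. We insert the formula $R_0(k)=\lim_{\delta\downarrow0}\im\int_0^\infty e^{-\delta s}e^{\im s(\Delta+k^2)}ds$ in \eqref{LS}, and obtain
\[
Z_1(t)=e^{\im t(\Delta-1)}w_*+\im\int_{-\infty}^te^{\im(t-s)(\Delta-1)}\Sigma(s)\,ds.
\]
This gives 3., and also 1.\ by the dispersive estimate for $e^{\im t\Delta}$.

For 4., note that $\Gamma(\kappa)=\partial_\kappa\iint\phi|z^\kappa|^2\Re z^\kappa\,dx\,dt$ and
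\begin{multline*}
|z^\kappa|^2\Re z^\kappa=\Re\Big(e^{\im\kappa}\big[\overline{Z_1}(Z_1^2+2Z_1Z_2)+\overline{Z_2}(Z_2^2+2Z_1Z_2)\big]\Big)\\
+\Re\big(e^{3\im\kappa}Z_1Z_2(Z_1+Z_2)\big).
\end{multline*}
The time integral of the last term vanishes, because the sum of three frequencies in $\operatorname{supp}c$ is never zero. Therefore $\Gamma(\kappa)=-\Im(e^{\im\kappa}\mathcal J)$, where
\[
\mathcal J=2\pi\iint\mathcal K(\nu_1,\nu_2)\,c(\nu_1)c(\nu_2)\overline{c(\nu_1+\nu_2)}\,d\nu_1d\nu_2.
\]
Fix a large $k$. Take $c\ge0$ supported very near the three points $9k^2+1$, $16k^2+1$ and $25k^2+2$, and positive at these points. Then the integrand is supported near $(9k^2+1,16k^2+1)$ and the symmetric point, where $\Re\mathcal K>0$ by Lemma \ref{lem:K}. Hence $\mathcal J\ne0$. Multiplying $c$ by a constant of modulus one multiplies $\mathcal J$ by the same constant, so we can arrange that $\Gamma(0)=\varsigma|\mathcal J|$.
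\end{proof}

\section{Moving the frequency}\label{sec:proofs}

We begin the proof of Theorem \ref{thm:step}. If $\omega_-=\omega'$ we take $u=u'$. Otherwise we rescale so that $\omega_-=1$, and we set $\eta=|\omega'-1|\in(0,\eta_1]$. The rescaling replaces the $H^1$ norm by an equivalent one. This is harmless, since all our errors will tend to zero with a parameter $\ep$. Let
\[
P'(t)=e^{\im(\omega't+\theta')}\phi_{\omega'}+W'(t)
\]
be the profile of $u'$, with $W'$ supported in $\{c'|t|\le|x|\le C'|t|\}$.

Apply Proposition \ref{prop:packet} with $k_0=2C'$ and $\varsigma=\operatorname{sign}(\omega'-1)$, write $\Gamma=\Gamma(0)$, and let $Y_\ep$ be given by Lemma \ref{lem:Y}. For small $\ep>0$ define $R$ and $T_\pm$ by
\begin{equation}\label{RT}
R=\ep^{-1/100},\qquad\frac{|\Gamma|\,\ep^3T_\pm^2}{2A(1)}=2^{\pm1}\eta.
\end{equation}
We use two parameters, $T\in[T_-,T_+]$ and $\vartheta\in\R$. Thus $T$ is of order $\ep^{-3/2}$, and $O(R^{-\infty})$ is smaller than any power of $\ep$. The packet will hit the soliton at $t=-T$, so we work with the time $s=t+T$. We set
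\[
W'_T(s)=W'(s-T),\qquad W(s)=W'_T(s)+e^{\im\vartheta}Y_\ep(s).
\]
The two summands have disjoint supports for $s<-T$. So $W$, as a function of $t$, is an incoming wave with radiation
\begin{equation}\label{neww}
w=w'+\ep e^{\im\vartheta}e^{\im T\Delta}w_*.
\end{equation}
Let $u$ be the incoming solution with profile $e^{\im(s+\vartheta)}\phi+W(s)$, continued to its maximal interval of existence. By Proposition \ref{prop:BW} it depends continuously on $(T,\vartheta)$.

Unless they are called absolute, the constants below may depend on $u'$, $w_*$ and $\eta$, but not on $\ep$, $T$, $\vartheta$. The symbol $o(\cdot)$ refers to $\ep\to0$, uniformly in $s$, $T$ and $\vartheta$.

\subsection{Before the collision}

\begin{lemma}\label{lem:before}
For small $\ep$, $u$ exists for $s\le-R$, and there $v=u-W$ has the form \eqref{mod} with
\[
N\lesssim\ep^{12/5},\qquad|M|\lesssim\ep^{24/5},\qquad|\omega-1|\lesssim\ep^{9/5},\qquad|\theta-s-\vartheta|\lesssim\ep^{3/10}.
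\]
\end{lemma}

\begin{proof}
We apply Proposition \ref{prop:newton} with $B=W$. Since $W$ vanishes where $|x|/|s|$ is small, we can take $h\lesssim|s|^{-1}$ and $\ell=O(|s|^{-\infty})$.

The supports of $W_T'$ and $Y_\ep$ can meet only if $|s|$ is comparable to $T$ and $s\ge-T$. In that case both functions are $O(T^{-1})$ in $W^{1,\infty}$, while $\|Y_\ep\|_{H^1}\lesssim\ep$. So the cross terms in $n(W)$ are $O(\ep T^{-2})$ in $H^1$. We can therefore take
\[
m=O(|s|^{-\infty})+C\ep T^{-2}\mathbf 1_{s\ge-T}.
\]
The integral of the second term is $O(\ep^{5/2})$.

Let $N_*(s)=|s|^{-1000}+\ep^{12/5}\mathbf 1_{s\ge-T}$. This function is nondecreasing, and $N_*\lesssim\ep^{12/5}$ for $s\le-R$. For fixed $\ep$, the quantities $N$, $M$, $\cS$, $\lambda$, $\omega-1$ and $\theta-s-\vartheta$ tend to zero faster than any power of $|s|$ as $s\to-\infty$. So the inequalities $N\le N_*$ and $|\omega-1|\le\eta_0$ hold near $-\infty$. Suppose that they hold up to a time $s\le-R$. Then
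\begin{gather*}
\ell(s)+\int_{-\infty}^s\ell=o(N_*(s)^2),\qquad\int_{-\infty}^sm=o(N_*(s)),\\
\int_{-\infty}^s(h^2+hN_*+N_*)=o(1).
\end{gather*}
By \eqref{n1} we have $\int_{-\infty}^s|\dot\omega|=o(1)$. Then \eqref{n3} gives first $M=o(N_*^2)$ and next $\cS=o(N_*^2)$. By \eqref{n4}, $N=o(N_*)$. Hence, by continuity, the two inequalities hold for all $s\le-R$.

Now \eqref{n2} gives $|\dot\lambda|\lesssim N_*^2$ and $|\dot\omega|\lesssim|\lambda|+N_*^2$. Integrating twice,
\[
|\omega-1|\lesssim|s|^{-1998}+\ep^{24/5}T^2\mathbf 1_{s\ge-T}\lesssim|s|^{-1998}+\ep^{9/5}\mathbf 1_{s\ge-T}.
\]
Integrating $|\dot\theta-1|\lesssim|\omega-1|+N_*$, we get $|\theta-s-\vartheta|\lesssim\ep^{9/5}T\lesssim\ep^{3/10}$.
\end{proof}

\subsection{The collision}
Let $\alpha=\theta(-R)+R$ and $\kappa=\vartheta-\alpha$, so that $\kappa=O(\ep^{3/10})$. Let $z=z^\kappa(s)$ and $\tilde z=\partial_\kappa z^\kappa(s)$. Both solve the linearized equation.

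\begin{lemma}\label{lem:collision}
For small $\ep$, $u$ exists for $|s|\le R$, and
\begin{equation}\label{coll}
u=W_T'+e^{\im(s+\alpha)}(\phi+\ep z+\varrho),\qquad\sup_{|s|\le R}\|\varrho(s)\|_{H^1}\le\ep^{7/4}.
\end{equation}
Moreover, $M_1(s):=Q(\phi+\varrho(s))-q$ satisfies $M_1(R)=\Gamma\ep^3+o(\ep^3)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Y} and parts 2 and 3 of Proposition \ref{prop:packet},
\[
\|e^{\im\vartheta}Y_\ep(s)-\ep e^{\im(s+\alpha)}z(s)\|_{H^1}\lesssim\ep^3/R\qquad\text{at }s=-R.
\]
Define $\varrho$ by the identity in \eqref{coll}. Lemma \ref{lem:before} then gives
\begin{equation}\label{start}
\|\varrho(-R)\|_{H^1}\lesssim\ep^{9/5},\qquad M_1(-R)=o(\ep^3).
\end{equation}
With $y=\ep z+\varrho$ and $U=u-W'_T=e^{\im(s+\alpha)}(\phi+y)$, we have
\begin{gather}
\im\partial_s\varrho=\cL\varrho-\cN(y)-G_W,\label{eqvarrho}\\
G_W=e^{-\im(s+\alpha)}\big(e[W_T']+n(W_T'+U)-n(W_T')-n(U)\big).\nonumber
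\end{gather}
Suppose that $[\varrho]\le\ep^{7/4}$ up to a time $s\le R$, so that $[y]\lesssim\ep$. For $|s|\le R$ the wave $W_T'$ is $O(T^{-1})$ in $W^{1,\infty}$ and vanishes for $|x|\le c'T/2$. Hence, in $L^1H^1$ on unit time intervals,
\[
\cN(y)=O(\ep^2),\qquad G_W=O(\ep T^{-2}+\ep^2T^{-1})=O(\ep^{7/2}).
\]
Lemma \ref{lem:linear} gives $[\varrho]\lesssim R^3\ep^{9/5}+R^4\ep^2=o(\ep^{7/4})$. By continuity, \eqref{coll} follows.

We turn to the mass. Since $\partial_sQ(U)=\<\phi+y,\im G_W\>$, the variation of
\[
Q(U)-q=M_1+\ep\<\phi,z\>+\ep\<z,\varrho\>+\tfrac12\ep^2\|z\|_{L^2}^2
\]
between $s=-R$ and $s=R$ is $O(R\ep^{7/2})=o(\ep^3)$. By part 2 of Proposition \ref{prop:packet}, at $s=\pm R$ we have
\[
\<\phi,z\>=O(R^{-\infty}),\qquad\|z+\im\tilde z\|_{L^2}=2\|Z_2\|_{L^2}=O(R^{-\infty}).
\]
So at these two times we may replace $\<z,\varrho\>$ by $\<-\im\tilde z,\varrho\>$, and $\|z\|_{L^2}^2$ by $\<-\im\tilde z,z\>$. The symmetry of $\cL$ and \eqref{eqvarrho} give
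\[
\partial_s\<-\im\tilde z,z\>=0,\qquad\partial_s\<-\im\tilde z,\varrho\>=-\<\tilde z,\cN(y)+G_W\>.
\]
Together with \eqref{start}, this yields
\[
M_1(R)=\ep\int_{-R}^R\<\tilde z,\cN(y)+G_W\>\,ds+o(\ep^3).
\]
Finally, $\cN(y)=\ep^2\phi(2|z|^2+z^2)+O(\ep^{11/4})$ in $L^2$. Therefore $M_1(R)=\ep^3\Gamma(\kappa)+o(\ep^3)$, and $\Gamma(\kappa)=\Gamma+o(1)$.
\end{proof}

\subsection{The drift}
For $R\le s\le T-R$ we take $B=W_T'+\ep e^{\im(s+\alpha)}z$ and $v=u-B$.

\begin{lemma}\label{lem:drift}
There is an absolute constant $\eta_1>0$ such that, for $\eta\le\eta_1$ and small $\ep$, the following holds. The solution $u$ exists for $R\le s\le T-R$, and $v$ has the form \eqref{mod} with
\begin{gather}
N^2\le|\Gamma|\ep^3,\qquad|\omega-1|\le3\eta,\label{boot}\\
\Big|\omega(s)-1-\frac{\Gamma\ep^3s^2}{2A(1)}\Big|\le\frac14\cdot\frac{|\Gamma|\ep^3s^2}{2A(1)}+o(1).\label{parabola}
\end{gather}
\end{lemma}

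\begin{proof}
We have $(\im\partial_s+\Delta)(e^{\im s}z)=-e^{\im s}\phi^2(2z+\bar z)$. So, by Proposition \ref{prop:packet} and Definition \ref{def:wave}, we can apply Proposition \ref{prop:newton} with
\[
h\lesssim\frac\ep s+\frac1{T-s},\qquad\ell=O(R^{-\infty}),\qquad m\lesssim\frac{\ep^3}{s^2}+\frac{\ep}{s(T-s)}+O(R^{-\infty}).
\]
For the cross terms in $n(B)$ we have estimated one factor $W_T'$ and one factor $z$ in $W^{1,\infty}$, and the third factor in $H^1$. Integrating over $[R,T-R]$,
\begin{equation}\label{ints}
\int h^2\lesssim R^{-1},\qquad\int h\lesssim\log T,\qquad\int\ell=O(R^{-\infty}),\qquad\int m\lesssim\ep^2.
\end{equation}
By Lemma \ref{lem:collision} and \eqref{n4}, at $s=R$ we have
\[
N+|\lambda|+|\omega-1|+|\theta-R-\alpha|\lesssim\ep^{7/4},\qquad M=\Gamma\ep^3+o(\ep^3),\qquad\cS=o(\ep^3).
\]

Take $\eta_1\le\eta_0/4$, and suppose that \eqref{boot} holds up to a time $s$. By \eqref{ints}, the integral of the right hand side of \eqref{n3} is $o(\ep^3)$. By \eqref{n1} and $T\lesssim\ep^{-3/2}$, we have $\int|\dot\omega|\lesssim1$. Therefore
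\[
M(s)=\Gamma\ep^3+o(\ep^3),\qquad\cS(s)=\Gamma\ep^3(\omega(s)-1)+o(\ep^3).
\]
Now \eqref{n4} and \eqref{n2} give, with an absolute constant $C_0$,
\begin{equation}\label{improve}
N^2+|\dot\lambda-\Gamma\ep^3|\le C_0\eta|\Gamma|\ep^3+o(\ep^3).
\end{equation}
Also $A(\omega)\dot\omega=\lambda+O(\ep^3)$, and $|A(1)/A(\omega)-1|\le C_0\eta$ after enlarging $C_0$. We integrate twice. The initial values contribute $O(\ep^{7/4}T)=o(1)$, and the term $O(\ep^3)$ contributes $O(\ep^3T)=o(1)$. If $C_0\eta_1$ is small enough, we obtain \eqref{parabola}.

By \eqref{RT} and \eqref{parabola} we have $|\omega-1|\le\frac52\eta+o(1)$. By \eqref{improve} we have $N^2\le\frac12|\Gamma|\ep^3$. This improves \eqref{boot}, and the lemma follows by continuity.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Fix a small $\ep$. The time $s=T-R$ corresponds to $t=-R$. On $[R,T-R]$ choose the continuous determination of $\theta$ with $\theta(R)=R+\vartheta+o(1)$, and set
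\[
\Phi_1(T,\vartheta)=\frac{\omega(T-R)-1}{\omega'-1}-1,\qquad\Phi_2(T,\vartheta)=\theta(T-R)-(\theta'-\omega'R).
\]
These functions are continuous on $[T_-,T_+]\times\R$, because $u$ and $\alpha$ depend continuously on $(T,\vartheta)$.

Since $\Gamma$ has the sign of $\omega'-1$, formulas \eqref{RT} and \eqref{parabola} give
\[
\Phi_1(T_-,\vartheta)\le\tfrac58-1+o(1)<0,\qquad\Phi_1(T_+,\vartheta)\ge\tfrac32-1+o(1)>0.
\]
By \eqref{n1}, $\Phi_2-\vartheta$ is bounded for fixed $\ep$. So for large $L$ we have $\Phi_2(T,-L)<0<\Phi_2(T,L)$ for all $T$. The Poincar\'e--Miranda theorem states that a continuous map from a rectangle to $\R^2$ with these boundary signs has a zero. We fix $(T,\vartheta)$ with $\Phi_1=\Phi_2=0$ and return to the time $t$.

By Lemma \ref{lem:drift} and the boundedness of $z$ in $H^1$,
\[
\|u(-R)-P'(-R)\|_{H^1}\lesssim\ep=o(R^{-9}).
\]
Let $\tau$ be the constant of Proposition \ref{prop:BW} for $P'$. Since $u'=u_{P'}$, part 2 of that proposition gives $\|u-u'\|_{H^1}\lesssim\ep R^3=o(1)$ on $[-R,-\tau]$. By continuous dependence on the fixed interval $[-\tau,0]$, the solution $u$ exists up to $t=0$ and
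\begin{equation}\label{close}
\sup_{-R\le t\le0}\|u(t)-u'(t)\|_{H^1}=o(1).
\end{equation}
For small $\ep$ we have $-R<t_0$, and \eqref{step1} follows from \eqref{neww} and \eqref{close}.

For $-R\le t\le t_0$, \eqref{step2} follows from \eqref{step0} and \eqref{close}. For $t\le-R$, Lemmas \ref{lem:before}, \ref{lem:collision} and \ref{lem:drift} show that $u(t)-W'(t)$ is within $O(\ep)$ of $\cT(1,\omega')$. Moreover $\sup_{t\le-R}\|W'(t)-e^{\im t\Delta}w'\|_{H^1}=o(1)$. This proves \eqref{step2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\Omega$ is uniformly continuous and bounded away from zero on compact intervals, we can choose $0=\sigma_0<\sigma_1<\cdots$, tending to infinity, with the following two properties. The numbers $\omega_j=\Omega(\sigma_j)$ satisfy $|\omega_j/\omega_{j+1}-1|\le\eta_1$. The numbers
\[
\gamma_j=\sup\big\{\|\phi_\omega-\phi_{\Omega(\sigma)}\|_{H^1}:\ \sigma_j\le\sigma\le\sigma_{j+1},\ |\omega-\omega_{j+1}|\le3|\omega_j-\omega_{j+1}|\big\}
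\]
are at most $\delta/2$ and tend to zero. Let $\delta_j=2^{-j}\delta/14$.

Start with $u_0=e^{\im\omega_0t}\phi_{\omega_0}$, $w_0=0$ and $t_0=0$. Suppose that $u_j$ is an incoming solution on $(-\infty,0]$, with frequency $\omega_j$ and radiation $w_j$. If $j\ge1$, choose $t_j\le t_{j-1}-1$ so negative that \eqref{step0} holds for $u_j$ and $t\le t_j$, with $\delta_j$ in place of $\delta$. For $j=0$ this condition is trivial. Theorem \ref{thm:step} then gives an incoming solution $u_{j+1}$ with frequency $\omega_{j+1}$ and radiation $w_{j+1}$.

By \eqref{step1}, $w_j$ converges in $H^1$ to some $w$, with $\|w-w_j\|_{H^1}\le2\delta_j$. In the same way, $u_j$ converges in $H^1$, uniformly on compact subsets of $(-\infty,0]$, to a solution $\underline u$ of \eqref{nls}. On $[t_{j+1},0]$ we have $\|\underline u-u_{j+1}\|_{H^1}\le\delta_j$.

Let $\sigma$ be the piecewise linear homeomorphism with $\sigma(-t_j)=\sigma_j$. For $t_{j+1}\le t\le t_j$, \eqref{step2} gives
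\[
\dist\big(\underline u(t)-e^{\im t\Delta}w,\ \cT_{\Omega(\sigma(-t))}\big)\le5\delta_j+\gamma_j.
\]
The right hand side tends to zero, and $\|w\|_{H^1}+5\delta_j+\gamma_j\le7\delta_0+\delta/2=\delta$. We conclude by taking $u(t)=\overline{\underline u(-t)}$ and $u_+=\bar w$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:linear}}
The $H^1$ bound goes back to Weinstein \cite{W85}. Let $\zeta=L_+^{-1}\chi$, which is radial and $O(e^{-|x|/2})$. By \eqref{chain}, the generator $-\im\cL$ acts as
\[
\zeta\mapsto-\im\chi,\qquad\im\chi\mapsto\psi,\qquad\psi\mapsto\im\phi,\qquad\im\phi\mapsto0.
\]
So the real span $X_d$ of these four functions is invariant, and on it the group grows at most like $(1+|t|)^3$. The space
\[
X_c=\{a+\im b\in H^1:\ a\perp\phi,\chi,\quad b\perp\psi,\zeta\}
\]
is also invariant. Since $\<\psi,\phi\>=0$, $\<\psi,\chi\>=A(1)$ and $\<\zeta,\phi\>=-A(1)$, we have $H^1=X_d\oplus X_c$. The $X_d$ component of $\rho$ is bounded by $C\|\rho\|_{\loc}$.

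The form $\<\cL\rho,\rho\>$ is conserved. It is coercive on $X_c$, by \eqref{coer} for $a$, and by $\ker L_-=\R\phi$ and $\<\zeta,\phi\>\ne0$ for $b$. Hence
\[
\|e^{-\im t\cL}\rho\|_{H^1}\lesssim\|\rho\|_{H^1}+(1+|t|)^3\|\rho\|_{\loc}.
\]
Duhamel's formula gives the stated bound for $\|\rho\|_{L^\infty(I_t,H^1)}$. The Strichartz estimate for $e^{\im t\Delta}$ on $I_t$, with the potential terms moved to the right hand side, gives
\[
\|\rho\|_{L^4(I_t,W^{1,4})}\lesssim\|\rho\|_{L^\infty(I_t,H^1)}+\|G\|_{L^1(I_t,H^1)}.
\]
Since $W^{1,4}\subset L^\infty$, the lemma follows.\qed

\subsection{Proof of Lemma \ref{lem:Y}}
For $F(\tau,y)$ defined for $0\le\tau\le1$ and for $t\le-1$, set
\[
(\mathcal CF)(t,x)=t^{-1}e^{\im|x|^2/4t}F(-1/t,x/t).
\]
Then $e[\mathcal CF]=t^{-2}\mathcal C(e[F])$ and $\|\mathcal CF(t)\|_{H^1}\lesssim\|\<y\>F(-1/t)\|_{H^1}$. Also $e^{\im t\Delta}w_*=\mathcal CF^0$, where $F^0=e^{\im\tau\Delta}f_0$ and $f_0(y)=(4\pi\im)^{-1}\hat w_*(y/2)$.

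For small $\ep$ let $F_\ep$ be the solution of \eqref{nls} on $[0,1]$ with $F_\ep(0)=\ep f_0$. For all $i$ and $j$ we have
\[
\|\partial_\tau^iF_\ep\|_{H^j}\lesssim\ep,\qquad\|F_\ep-\ep F^0\|_{H^j}\lesssim\ep^3\tau.
\]
By the equations, all $\tau$-derivatives of $F_\ep$ and $F^0$ at $\tau=0$ are supported in $\operatorname{supp}f_0$. Let $\varkappa\in C_c^\infty(\{|y|>k_0\})$ be real, radial and equal to $1$ near $\operatorname{supp}f_0$. Taylor's formula in $\tau$ shows that $e[\varkappa F_\ep]$ and $(1-\varkappa)F^0$ are $O(\tau^K)$ for every $K$ in the norm $\|\<y\>\cdot\|_{H^1}$, uniformly in $\ep$.

We set $Y_\ep=\mathcal C(\varkappa F_\ep)$. The bounds on $e[Y_\ep]$ and on $Y_\ep-\ep e^{\im t\Delta}w_*$ follow from the above. The other bounds hold because the first derivatives of the phase $|x|^2/4t$ are bounded on the support of $Y_\ep$.\qed

\subsection{Proof of Proposition \ref{prop:BW}}
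By scaling we assume $\omega=1$. Let $u$ be a solution near a time $t_0\le-\tau$, and write $u=P+e^{\im(t+\theta)}\rho$. Then $\im\partial_t\rho=\cL\rho+G$. Up to complex conjugations and bounded factors depending only on $t$, $G$ is a sum of the following terms.
\begin{itemize}
\item The error $e[P]$. It is $O(|t|^{-\infty})$ in $H^1$, because $W$ vanishes for $|x|<c|t|$.
\item Terms $\phi W\rho$, of size $O(|t|^{-\infty})\|\rho\|_{H^1}$ in $H^1$.
\item Terms $W^2\rho$, of size $O(t^{-2})\|\rho\|_{H^1}$ in $H^1$ and $O(|t|^{-\infty})\|\rho\|_{H^1}$ in $\|\cdot\|_{\loc}$.
\item Terms $\phi\rho^2$, $W\rho^2$ and $\rho^3$. By \eqref{tri} they are $O([\rho](t)^2)$ in $L^1(I_t,H^1)$ as long as $[\rho]\le1$.
\end{itemize}
Suppose that
\begin{equation}\label{apriori}
[\rho](s)\le|s|^{-5}\qquad\text{for }t_0\le s\le t,
\end{equation}
where $t\le-\tau$, and let $\mu(t)=\sup_{t_0\le s\le t}[\rho](s)$. Since $1+t-s\le|s|$, Lemma \ref{lem:linear} gives
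\[
\mu(t)\lesssim|t_0|^3\|\rho(t_0)\|_{H^1}+O(|t|^{-\infty})+\mu(t)\int_{-\infty}^ts^{-2}ds.
\]
For large $\tau$ the last term can be absorbed, so
\begin{equation}\label{mu}
\mu(t)\lesssim|t_0|^3\|\rho(t_0)\|_{H^1}+O(|t|^{-\infty}).
\end{equation}
If $\|\rho(t_0)\|_{H^1}\le|t_0|^{-9}$, the right hand side is $O(|t|^{-6})$. By continuity, for large $\tau$, the solution exists on $[t_0,-\tau]$ and satisfies \eqref{apriori} and \eqref{mu} there.

If $u_1$ and $u_2$ both satisfy \eqref{apriori} on $[t_0,-\tau]$, the same argument applies to their difference, and now the term $e[P]$ is absent. This gives
\begin{equation}\label{lip}
\sup_{t_0\le t\le-\tau}[u_1-u_2](t)\lesssim|t_0|^3\|u_1(t_0)-u_2(t_0)\|_{H^1}.
\end{equation}

For large integers $j$ let $u^j$ be the solution with $u^j(-j)=P(-j)$. By \eqref{mu} we have $\|u^{j+1}(-j)-P(-j)\|_{H^1}=O(j^{-\infty})$. By \eqref{lip} it follows that $[u^{j+1}-u^j]=O(j^{-\infty})$ on $[-j,-\tau]$. So $u^j$ converges to a solution $u_P$ on $(-\infty,-\tau]$, which satisfies \eqref{apriori} and $\|u_P-P\|_{H^1}=O(|t|^{-\infty})$.

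Part 2 follows from \eqref{lip}. Uniqueness follows from part 2 by letting $R\to\infty$. In part 3 the convergence of $u^j$ is uniform in the parameter, and each $u^j$ depends continuously on it.\qed

\end{document}
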